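\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{mytheorem}{Theorem}
\renewcommand{\themytheorem}{\Alph{mytheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\N{\mathbb N}
\newcommand\A{\mathbb A}
\newcommand\F{\mathbb F}
\newcommand\PP{\mathbb P}
\newcommand\LL{\mathcal L}
\newcommand\DD{\mathcal D}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cl}{Cl}

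\title[Automorphisms of affine three-space]{Generators of the automorphism group of affine three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give generators for the group of polynomial automorphisms of $\C^3$. They are the automorphisms that fix a polynomial whose generic fibre is a surface $uv=p(s)$, and it is enough to use the polynomials reached from a coordinate by local slice constructions. It follows that every polynomial automorphism of $\C^3$ is a composition of permutations of the coordinates and of birational maps that change only one coordinate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{polynomial automorphism} of the complex affine space $\A^n$ is a polynomial map $\A^n\to\A^n$ with a polynomial inverse. The first thing one would like to know about the group $\Aut(\A^n)$ is a set of generators, and this is one of the problems in Kraft's list \cite{Kraft}. For $n=1$ all automorphisms are affine. For $n=2$ the affine and triangular ones generate the group, by the theorem of Jung and van der Kulk \cite{Jung,vdK}. For $n=3$, Shestakov and Umirbaev \cite{SU} showed that they generate a proper subgroup, called the tame subgroup (see \cite{Kuroda} for positive characteristic). Much is now known about this subgroup \cite{Wright,LP}, and generators have been found for groups of graded automorphisms \cite{Trushin}. To our knowledge, no set of generators has been established for the whole of $\Aut(\A^3)$. We give one here.

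Write $B=\C[x,y,z]$ and $G=\Aut_\C(B)$. We call $g\in B\setminus\C$ a \emph{Danielewski polynomial} if, with $K=\C(g)$, there is an isomorphism of $K$-algebras
\[B\otimes_{\C[g]}K\simeq K[u,v,s]/(uv-p(s)),\qquad p\in K[s]\setminus K.\]
Examples are the coordinates, for which $\deg p=1$, the quadratic form $q=xz-y^2$, and Freudenburg's quintic $zq^2+2x^2yq+x^5$. The stabiliser $G_g=\{\varphi\in G\mid\varphi(g)=g\}$ is a group of automorphisms of a surface. It consists of those $K$-automorphisms of $uv=p(s)$ that preserve $B$, and the automorphisms of such a surface are explicitly known \cite{ML}.

We say that two Danielewski polynomials are \emph{adjacent} if some nonzero locally nilpotent derivation of $B$ annihilates both. Let $\LL$ be the set of those that are joined to $x$ by a finite chain of adjacent ones. This set is built recursively from $x$. Indeed, the kernels of all locally nilpotent derivations annihilating $g$ are obtained from $K[u]$ by repeatedly exchanging $u$ with $v$ and replacing $s$ with $s+u\,r(u)$. This is the local slice construction of Freudenburg \cite{Fre97}, in the form given by Daigle \cite{Dai03,Dai04}.

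\begin{mytheorem}\label{ThmA}
The group $\Aut_\C(\C[x,y,z])$ is generated by the stabilisers $G_g$ of the Danielewski polynomials $g\in\LL$.
\end{mytheorem}

In particular, $\Aut(\A^3)$ is generated by automorphisms that fix a nonconstant polynomial. The Cremona group in dimension three is not generated by linear and Jonqui\`eres maps \cite{BLZ}. Theorem~\ref{ThmA} implies that such maps nevertheless suffice to factor all polynomial automorphisms.

\begin{mytheorem}\label{ThmB}
Every polynomial automorphism of $\A^3$ is a composition of permutations of the coordinates and of birational maps
\[(x,y,z)\mapsto\Big(x,y,\frac{az+b}{cz+d}\Big),\qquad a,b,c,d\in\C(x,y).\]
\end{mytheorem}

The proof uses the degenerations of $B$ to Gorenstein simplicial toric rings. In Section~\ref{Sec:Chambers} we group the corresponding degree functions into polyhedral cones, called chambers. Each coordinate system gives a chamber, and the chambers of tame coordinate systems are the apartments of Lamy and Przytycki \cite{LP}. The other chambers have walls, across which the toric ring undergoes a mutation of Markov type, as in \cite{HP,AK}. Danielewski polynomials appear on the boundary of the chambers, which is studied in Section~\ref{Sec:Sides}. In Section~\ref{Sec:Descent} we show that all descending sequences of mutations from a given chamber lead to the same coordinate system, if any, up to the group generated in Theorem~\ref{ThmA}. For derivations that are homogeneous for a positive grading, a descent of this kind is due to Daigle and Russell \cite{DR}.

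In Section~\ref{Sec:Path} we join any two coordinate systems by a chain of chambers. To do so we walk along the boundary of a pseudo-effective cone, as in the proof of the Sarkisov program by Hacon and McKernan \cite{HM}; see \cite{DL} for the logarithmic version on affine surfaces. The argument that controls the degenerations met on the way is modelled on one of Xu and Zhuang \cite{XZ}. Related valuations are used in \cite{Liu} to study automorphisms of affine log Calabi--Yau varieties.

\section{Notation and reminders}

We put $X=\Spec B=\A^3$ and $\omega=dx\wedge dy\wedge dz$. We denote by $G'\subset G$ the subgroup generated by the $G_g$ with $g\in\LL$. It contains the permutations of $x,y,z$. It also preserves $\LL$, since $G$ preserves adjacency.

\subsection{Kernels and Danielewski polynomials}
By a \emph{kernel} of an algebra we mean the kernel of a nonzero locally nilpotent derivation. If no algebra is named, it is $B$.

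\begin{theorem}\label{Known} The following hold.
\begin{enumerate}
\item \textup{(Miyanishi, see \cite{Fre17}; \cite{AHE})} Every kernel is factorially closed in $B$ and is a polynomial ring in two variables. A factorially closed subalgebra of $B$ of transcendence degree one has the form $\C[g]$.
\item \textup{\cite{Dai04,Dai07}} If two distinct kernels intersect in $\C[g]\ne\C$, then $g$ is a Danielewski polynomial.
\item \textup{\cite{Dai03}} Let $K$ be a field of characteristic zero and $p\in K[s]\setminus K$. The $K$-algebra $K[u,v,s]/(uv-p(s))$ determines $\deg p$. Its kernels are permuted transitively by the group generated by the exchange $u\leftrightarrow v$ and the triangular automorphisms $(u,s)\mapsto(u,s+u\,r(u))$, $r\in K[u]$.
\end{enumerate}
\end{theorem}

The \emph{type} of a Danielewski polynomial $g$ is the integer $\deg p$. If $A$ is a kernel containing $g$, then $A\otimes_{\C[g]}K=K[u]$ for a suitable presentation $uv=p(s)$. A polynomial in two variables whose generic fibre is a line is a variable, so $A=\C[f,g]$ for some $f$.

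\subsection{Semidegrees}
A \emph{semidegree} is the negative $w$ of a real valuation that is trivial on $\C$. The graded domain associated with $w$ is denoted by $\gr_wB$. The \emph{rank} of $w$ is the dimension over $\Q$ of the span of its values. If $w\ge0$ on $B\setminus\{0\}$, we say that $w$ is \emph{nonnegative}. Then $B_w=\{b\in B\mid w(b)\le0\}$ is a factorially closed subalgebra, and we say that $w$ is \emph{positive} if $B_w=\C$.

For an affine cone $Y$, we write $Y^*$ for the complement of the vertex.

\begin{lemma}\label{Topology}
Let $w$ be a positive integer-valued semidegree such that $Y=\Spec\gr_wB$ is a Gorenstein threefold with rational singularities. Then $H^2(Y^*,\F)=0$ for every field $\F$, and $\Cl(Y)$ is finite.
\end{lemma}

\begin{proof}
The spectrum $\mathcal X$ of the Rees algebra of $w$ is a cone. It contains $Y$ as a principal divisor with complement $X\times\C^*$. Since $H^j_c(X\times\C^*)=0$ for $j<7$, we have
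\[H^2(Y^*)=H^3_c(Y)=H^3_c(\mathcal X)=H^2(\mathcal X^*).\]
Transversally to the $\C^*$-orbits, $Y^*$ has Du Val singularities. Hence $\mathcal X^*$ has transversally at most isolated three-dimensional hypersurface singularities, and their links are simply connected. So $H^2(\mathcal X^*)$ injects into $H^2(\mathcal X^*\setminus\operatorname{Sing}Y)$. This group vanishes by the Gysin sequence, because $H^2(X\times\C^*)=0$ and $Y$ is principal.

Finally, $\Proj\gr_wB$ is a log del Pezzo surface, and the vanishing for $\F=\Q$ says that $b_2=1$. Hence $\Cl(Y)$ is finite.
\end{proof}

\section{Chambers}\label{Sec:Chambers}

\subsection{Frames}

\begin{notation}
Let $M\subset\Z^3$ be a subgroup of finite index $N$ containing $\kappa=(1,1,1)$, and let $\Gamma=M\cap\N^3$. Then $Y_0=\Spec\C[\Gamma]$ is the quotient of $\A^3$ by a diagonal subgroup $\Phi\subset\mathrm{SL}_3(\C)$ of order $N$. Let $\rho_1,\rho_2,\rho_3$ be the standard basis, let $\gamma_i=h_i\rho_i$ generate $M\cap\N\rho_i$, and put $d_i=N/h_i$. This is the order of the subgroup of $\Phi$ fixing the $i$-th axis pointwise. Thus
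\begin{equation}\label{Congruence}
m_j\equiv m_l\pmod{d_i}\qquad\text{for }m\in M,\ \{i,j,l\}=\{1,2,3\}.
\end{equation}
The three charts $U_i=\{\chi^{\gamma_i}\ne0\}$ cover $Y_0^*$, and
\[\C[U_i]=\C[g^{\pm1},u,v,s]/(uv-s^{d_i}),\qquad g=\chi^{\gamma_i},\ s=\chi^\kappa.\]
For $w\in\R^3$ we put $|w|=w_1+w_2+w_3$.
\end{notation}

\begin{definition}
A \emph{frame} is a basis $(b_m)_{m\in\Gamma}$ of $B$ with $b_0=1$ and
\[b_mb_n=b_{m+n}+\sum_{R\ne0}c^R(m,n)\,b_{m+n-R}.\]
The $R\in M$ with $c^R\ne0$ are its \emph{shifts}. We require that the shifts and the nonzero elements of $\Gamma$ are positive for some total order on the group $M$. The \emph{cone} of the frame is
\[C=\{w\in\R^3_{\ge0}\mid w\cdot R\ge0\text{ for all shifts }R\}.\]
We write $g_i=b_{\gamma_i}$.
\end{definition}

Each $w\in C$ defines a nonnegative semidegree
\[w\Big(\sum a_mb_m\Big)=\max\{w\cdot m\mid a_m\ne0\},\]
which is positive exactly when all $w_i$ are. The algebra $\gr_wB$ has the same basis, and only the shifts with $w\cdot R=0$ remain. So it equals $\C[\Gamma]$ for $w$ in the interior of $C$. We regard $C$ as a set of semidegrees. In this sense, the cones of two frames may have points in common.

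If a shift $R$ is \emph{indecomposable}, that is, not a sum of two or more shifts, then associativity says that $c^R$ is a symmetric Hochschild cocycle of $\C[\Gamma]$. It thus has a class in the space $T^1(Y_0)$ of first order deformations.

\begin{definition}
A \emph{chamber} is a frame whose cone has nonempty interior and whose indecomposable shifts all have a nonzero class. We denote a chamber by its cone $C$, and we call $N=N(C)$ its \emph{index}.
\end{definition}

\begin{lemma}\label{Extend}
Consider a frame, and let $\Sigma$ be the semigroup generated by its shifts. Adding to each $b_m$ a suitable combination of the $b_{m-R}$ with $R\in\Sigma$, one obtains a chamber whose shifts lie in a finitely generated subsemigroup of $\Sigma$. This chamber contains all the semidegrees of the cone of the frame.
\end{lemma}

\begin{proof}
Choose finitely many generators $m_j$ of $\Gamma$, and replace each $b_m$ with a monomial of exponent $m$ in the $b_{m_j}$. Finitely many binomial relations present $\Gamma$. Their expansions in the new basis involve finitely many $R\in\Sigma$, which generate a semigroup $\Sigma_0$. By induction along the well-ordered set $\Gamma$, all shifts now lie in $\Sigma_0$. Choose an integral $w^0$ that is positive on $\Sigma_0$ and on $\Gamma\setminus\{0\}$.

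Go through the $R\in\Sigma_0$ in order of increasing $w^0\cdot R$. If $R$ is an indecomposable shift and $c^R$ is a coboundary, remove it by a substitution $b_m\mapsto b_m+a(m)b_{m-R}$. Apart from $c^R$, this only affects the $c^{R'}$ with $R'\in R+\Sigma_0$. Each $b_m$ is changed finitely many times, and the limit is a chamber.
\end{proof}

We shall apply this lemma as follows. A splitting of the filtration identifies $B$ with $\gr_wB$ as a vector space. A frame of $\gr_wB$ consisting of homogeneous elements then becomes a frame of $B$, for the order that compares $w$-degrees first.

A \emph{direction} of $C$ at $w$ is a vector $\delta$ with $w+\varepsilon\delta\in C$ for small $\varepsilon>0$. It defines a semidegree on $\gr_wB$ by the formula above.

\begin{lemma}\label{Germ}
Let $w$ be a common point of two chambers, and let $\delta,\delta'$ be directions of these chambers at $w$ that agree on the homogeneous elements of $\gr_wB$. Then $w+\varepsilon\delta$ and $w+\varepsilon\delta'$ are the same semidegree for all small $\varepsilon>0$.
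\end{lemma}

\begin{proof}
On a given $b\in B$ with leading form $\bar b$, both take the value $w(b)+\varepsilon\delta(\bar b)$ for small $\varepsilon$. Apply this to the finitely many elements of the two frames indexed by generators of the two semigroups. Each semidegree is then bounded above by the other.
\end{proof}

\subsection{The shape of a chamber}

\begin{lemma}\label{Shape}
Let $C$ be a chamber.
\begin{enumerate}
\item Every indecomposable shift has a nonzero class on some $U_i$, and then has the form $q\kappa-n\gamma_i$ with $2\le q\le d_i$ and $n\in\Z$. Consequently
\[C=\{w\in\R^3_{\ge0}\mid w_i\le\beta_i|w|\text{ for }i=1,2,3\}\]
for some rational numbers $\beta_i\in(0,1]$ with sum greater than $1$, and $\beta_i=1$ if $d_i=1$.
\item The integers $d_1,d_2,d_3$ are pairwise coprime and $N=d_1d_2d_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $H^1(Y_0^*,\Theta)=H^1(\A^3\setminus\{0\},\Theta)^\Phi=0$, where $\Theta$ is the tangent sheaf. So $T^1(Y_0)$ injects into $\bigoplus T^1(U_i)$; compare \cite{Altmann}. The space $T^1(U_i)$ is spanned by the deformations $uv=s^{d_i}+\varepsilon g^ns^{d_i-q}$ with $2\le q\le d_i$. Every shift is a sum of indecomposable ones, so $C$ has the stated form.

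(2) Put $M_i=\{m\in M\mid m_i=0\}$. Taking $H^1$ of the charts $U_i$ and of their intersections gives the \v Cech complex
\[0\to\bigoplus\Z\gamma_i\to\bigoplus M_i\to M\to0.\]
After tensoring with a field $\F$, its middle cohomology is a subquotient of $H^2(Y_0^*,\F)$, which vanishes by Lemma~\ref{Topology}. The ranks are $3,6,3$, so the complex is exact over every field, hence over $\Z$. Comparing it with the corresponding complex for $\Z^3$, we get $h_1h_2h_3N=N^3$, that is, $N=d_1d_2d_3$. If a prime $\ell$ divided two of the $d_i$, then \eqref{Congruence} would give $M=\sum M_i\subset\ell\Z^3$, whereas $\kappa\in M$.
\end{proof}

A chamber of index $1$ has no shifts, so its frame consists of the monomials in a coordinate system. These chambers are therefore the $\varphi(C_0)$ with $\varphi\in G$, where $C_0$ is the chamber of $(x,y,z)$.

\subsection{Walls and reductions}

If $\beta_i<1$, the facet $w_i=\beta_i|w|$ of $C$ is called \emph{wall $i$}. A nonzero point lies on at most two walls, and a point of rank two lies on at most one.

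\begin{lemma}\label{Wall}
Suppose that $\beta_3<1$. There are positive integers $e,k,\alpha,\alpha'$ with
\[d_3=e\alpha,\quad\alpha\ge2,\quad\alpha+\alpha'=kd_1d_2,\quad\gcd(\alpha,\alpha')=1,\quad\beta_3=\frac{\alpha}{\alpha+\alpha'},\]
such that the following hold for every positive $w$ on wall $3$ but not on wall $1$. Put $Y=\Spec\gr_wB$, $g=g_3$ and $s=b_\kappa$.
\begin{enumerate}
\item For some $c\in\C^*$ we have
\[\C[Y][g^{-1}]=\C[g^{\pm1},u,v,s]/(uv-(s^\alpha-cg^k)^e),\]
and $g_2$ is the product of $u^{d_1}$ and a power of $g$.
\item If $w$ is not on wall $2$ either, then
\[Y\simeq\{uv=(\sigma^\alpha-\xi^{\alpha'})^e\}/\mu_{d_1d_2},\]
where the group acts diagonally on $\A^4$, with opposite faithful characters on $\sigma$ and $\xi$. Moreover $Y\not\simeq Y_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $Y$ degenerates to $Y_0$, it is Gorenstein with rational singularities. It only depends on the face containing $w$, so $\Cl(Y)$ is finite by Lemma~\ref{Topology}.

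(1) All shifts with $w\cdot R=0$ have a positive first coordinate. So $\rho_1$ defines a filtration of $\C[Y][g^{-1}]$ with graded ring $\C[U_3]$, in which $g,u,s,v$ have degrees $0,0,1,d_3$. We lift the generators and the relation, and absorb into $v$ the terms divisible by $u$. This gives a single relation $uv=p(g,s)$, where $p$ is $w$-homogeneous and monic of degree $d_3$ in $s$. The same $p$ occurs at nearby points of wall $3$, since it is homogeneous for all of them.

The class group is finite, so $p$ is a power of an irreducible polynomial. This polynomial is not linear in $s$. Otherwise, at a general point of the wall, the filtration would define a trivial deformation of $U_3$. But the first nonzero term of this deformation is the cocycle of an indecomposable shift $q\kappa-n\gamma_3$ with $n\ge1$, whose class on $U_3$ is nonzero.

Hence $p=(s^\alpha-cg^k)^e$ with $\alpha\ge2$ and $\gcd(\alpha,k)=1$. Homogeneity means that $\alpha|w|=kd_1d_2w_3$. The numerical statements follow, because $\alpha$ is prime to $d_1d_2$.

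(2) Now $\C[Y]$ is graded by $M/\Z(\alpha\kappa-k\gamma_3)$. The units of $\C[Y][g^{-1}]$ are the scalar multiples of powers of $g$, and $\Cl(Y)$ is finite, so $\{g=0\}$ is irreducible. The function $\lambda=s^\alpha/g^k$ has degree zero, so it has a pole along this divisor.

The monomials in $g^{\pm1}$, $s$ and one of $u,v$ form a basis of $\C[Y][g^{-1}]$. In each graded piece they form a geometric sequence with ratio $\lambda$, and $\C[Y]$ is spanned by an initial segment of it. Comparing dimensions, this segment consists of the monomials whose exponent lies in $\Gamma$. Writing $g=\xi^{d_1d_2}$ and $s=\sigma\xi$, multiplying $u,v$ by powers of $\xi$, and rescaling, we get the stated form.

The transversal singularities of $Y$ are $A_{d_1-1}$, $A_{d_2-1}$ and $A_{e-1}$. None of them is $A_{d_3-1}$, so $Y\not\simeq Y_0$.
\end{proof}

In particular $\beta_i\ne\frac12$. We call wall $i$ \emph{descending} if $\beta_i>\frac12$.

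In case (2), the quotient map of the action of the two-dimensional torus is $\lambda=\sigma^\alpha/\xi^{\alpha'}$. Its fibres over $0$ and $\infty$ are irreducible, of multiplicities $\alpha$ and $\alpha'$. The fibre over $1$ has two components, and the others are integral.

More generally, at a positive point $w$ of rank two of a chamber, the fractions of degree zero in $\gr_wB$ form the function field of a projective line. A general direction induces the pole order at some point of this line, and we say that it \emph{selects} the corresponding fibre. Two directions selecting the same fibre differ only by a scaling and by a linear form in the grading. So Lemma~\ref{Germ} gives:
\begin{equation}\label{Select}\tag{$*$}
\parbox{0.85\textwidth}{two chambers with directions selecting the same fibre at $w$ have a common point of rank three.}
\end{equation}
On wall $3$, the chamber $C$ selects the fibre $\xi=0$, of multiplicity $\alpha'$.

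\begin{definition}
Suppose that wall $3$ is descending, that is, $\alpha'<\alpha$. The invariant monomials in $\sigma$, $\xi$ and one of $u,v$ form a frame of $\C[Y]$ for the order with $\xi^{\alpha'}>\sigma^\alpha$. Its toric variety is $\{uv=\pm\xi^{e\alpha'}\}/\mu_{d_1d_2}$, which has index $N\alpha'/\alpha<N$. Identify $\C[Y]$ with $B$ through the frame of $C$. Lemma~\ref{Extend} then gives a chamber of that index, which contains the whole wall and has directions selecting the fibre $\sigma=0$. Any chamber obtained in this way is called a \emph{reduction} of $C$ across this wall.
\end{definition}

\section{Sides and cusps}\label{Sec:Sides}

\begin{definition}
Let $C$ be a chamber. If $\beta_1+\beta_2\ge1$, then $C$ contains a point $w$ with $w_3=0<w_1,w_2$, and we call $B_w=\C[g_3]$ a \emph{side} of $C$. If $\beta_1=1$, we call $B_{\rho_1}$ a \emph{cusp} of $C$. The same applies to the other indices. The chamber is \emph{minimal} for the side $\C[g_3]$ if it has no descending wall $1$ or $2$.
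\end{definition}

If $\C[g_3]$ is a side and wall $1$ is descending, then this wall contains $(\beta_1,1-\beta_1,0)$. So $\C[g_3]$ is also a side of the reductions across it. After finitely many reductions we thus reach a chamber that is minimal for this side. Such a chamber has $\beta_1=1$ or $\beta_2=1$, so it has a cusp containing $g_3$.

\subsection{Kernels with two Danielewski polynomials}

For a kernel $A$, let $D$ be the irreducible locally nilpotent derivation with kernel $A$, which is unique up to a scalar. Put
\[F_n=\ker D^{n+1},\qquad I_n=D^n(F_n)\simeq F_n/F_{n-1}.\]
Each $I_n$ is an ideal of $A$. An irreducible curve in $S=\Spec A$ is called \emph{special} if $I_1$ vanishes on it. As in Kaliman's work \cite{Kaliman}, we use the acyclicity of $X$ to study these curves.

\begin{proposition}\label{TwoPolynomials}
Let $A$ be a kernel containing Danielewski polynomials $g,g'$ with $\C[g]\ne\C[g']$, and let $d$ be the type of $g$. After adding a constant to $g$, there are $f$ and $d'\ge1$ with $A=\C[f,g]$ and
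\[I_n=\big(f^{\,n-\lfloor n/d\rfloor}g^{\,n-\lfloor n/d'\rfloor}\big)\qquad\text{for all }n.\]
Moreover, some chamber has the cusp $A$ and the side $\C[g]$.
\end{proposition}

\begin{proof}
{\bf (A)} Write $A=\C[f,g]$. Over $K=\C(g)$ we have $D=u\partial_s+p'(s)\partial_v$ up to a unit, so $I_n\otimes K=(u^{n-\lfloor n/d\rfloor})$. Thus at most one special curve is not a fibre of $g$. It exists if and only if $d\ge2$, and it has an equation $a(g)f+b(g)=0$. We call $d$ its \emph{type}; this number is determined by the ideals $I_n$.

The same holds for $g'$, and the variables $g,g'$ of $A$ have no common fibre. So there are at most two special curves. If there are two, one is a fibre of $g$ and the other is a fibre of $g'$. The latter is a line, so $a$ is constant. In all cases the union of the special curves has simple normal crossings.

{\bf (B)} We prove that $I_n$ is principal. Over the complement $S^\circ$ of a finite subset of $S$, the algebra $B$ is locally either $\mathcal O[s]$ or $\mathcal O[s,v]/(uv-P(s))$, where $u$ defines a special curve and $P$ is monic. Put $\bar X=\Proj\bigoplus F_n$ over $S^\circ$. The complement of $X$ in $\bar X$ is a section $E$, and $\operatorname{div}\omega=-2E$. Along $E$ and over a special curve, $(\bar X,E)$ is \'etale locally the product of a curve with the quotient of $(\A^2,\text{line})$ by a finite group of homotheties. Elsewhere $\bar X$ and $E$ are smooth. So the pair is plt.

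Choose a smooth $Z\supset X$, projective over $S$, with simple normal crossing boundary $\Delta=E+\sum E_i$, and with a morphism $\nu$ to $\bar X$ over $S^\circ$. We claim that there is a $\Q$-divisor $L=E+\sum l_iE_i$ that equals $\nu^*E$ over $S^\circ$ and has degree zero on all complete curves in $\Delta$.

Let $L_0$ be the closure of $\nu^*E$, and let $\pi\colon\Delta\to S$ be the projection. Over $S^\circ$, the fibres of $\pi$ are fibres of a resolution of quotient singularities. So $\pi_*\Q=\Q$ and $R^1\pi_*\Q=0$ there, and $L_0$ defines a section of $R^2\pi_*\Q$ with finite support. We have $H^2_c(S,R^1\pi_*\Q)=0$ and $H^3_c(S,\pi_*\Q)=H^3_c(\A^2,\Q)=0$. By the Leray spectral sequence, this section comes from $H^2_c(\Delta,\Q)$. It lifts further to $H^2_c(Z,\Q)$, because $H^3_c(X)=0$.

As $H^2(X)=0$, the image of this lift in $H^2(Z,\Q)$ is the class of a divisor $L_1$ supported on $\Delta$. It has degree zero on general fibres, so it does not involve $E$. Over $S^\circ$ it is $\nu$-exceptional and numerically $\nu$-trivial, hence zero. So $L=L_0-L_1$ is as claimed.

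The negative part $L^-$ of $L$ lies over finitely many points. If it were nonzero, then on a general hyperplane section $Z_1$ we would have $(L^-)^2\cdot Z_1<0$, hence $L\cdot L^-\cdot Z_1>0$, which is false. So $L$ is effective, and therefore nef and big over $S$. By Kawamata--Viehweg vanishing, the restriction
\[H^0\big(Z,\operatorname{div}\omega+E+\lceil(n+1)L\rceil\big)\to H^0\big(E,K_E+\lceil(n+1)L|_E\rceil\big)\]
is surjective. The divisor on the left has coefficient $n$ along $E$, so the source is contained in $F_n$. It agrees with $F_n$ over $S^\circ$, since $(\bar X,E)$ is plt. So the target is a submodule of finite colength of $I_n$.

Now $L|_E$ is numerically trivial over $S$. It is thus the pull-back of a $\Q$-divisor $\Xi$ on $S$, whose fractional part is supported on the special curves. These have simple normal crossings, so the target is the invertible module $H^0(S,K_S+\lceil(n+1)\Xi\rceil)$. An ideal of $A$ containing a principal ideal with finite colength is equal to it. Hence $I_n$ is principal.

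{\bf (C)} To obtain the formula, it remains to exclude a single special curve $\Lambda=\{u=0\}$ with $u=a(g)f+b(g)$ and $a$ nonconstant. By (B), we would have $B=A[s,v]/(uv-P(s))$ with $P$ monic of degree $d\ge2$. The preimage of $\Lambda$ in $X$ is then $\Lambda'\times\A^1$, where $\Lambda'$ is integral and finite of degree $d$ over $\Lambda$. Its complement is $(S\setminus\Lambda)\times\A^1$.

Hence $\chi(\Lambda')=\chi(\Lambda)\le0$. On the other hand $\chi(\Lambda')\le d\chi(\Lambda)$, with equality only if the covering is \'etale. So $\Lambda'\to\Lambda$ is a connected \'etale covering of $\C^*$ of degree $d$. But the Gysin sequences of $X$ and $S$ identify both $H_1(\Lambda',\Z)$ and $H_1(\Lambda,\Z)$ with $H_2(S\setminus\Lambda,\Z)$, compatibly with this covering. This forces $d=1$, a contradiction.

{\bf (D)} Choose $y_n\in F_n$ such that $D^ny_n/n!$ is the above generator of $I_n$. The products of the $y_n$ with the monomials in $f,g$ form a basis of $B$. To the basis element with $D^nb/n!=f^ig^j$, give the exponent
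\[m=\big(n,\ di-(d-1)n,\ d'j-(d'-1)n\big).\]
This is a frame whose shifts have a positive first coordinate. Lemma~\ref{Extend} gives a chamber with cusp $A$, and with $g_2=f$ and $g_3=g$.
\end{proof}

In this situation, every $s\in F_1$ is integral over $\C[g]$ modulo $f$. Indeed, $F_{d-1}/fF_{d-1}$ is a saturated finite $\C[g]$-submodule of $B/fB$. For $d\ge2$ it contains $s$, and it is a subring because it becomes one over $K$. For $d=1$ we only use this remark when $f$ divides $Ds$, and then $s\in A+fB$.

\subsection{Chambers with a cusp}

\begin{lemma}\label{Cusp}
Let $C$ be a chamber with $\beta_1=1$, and let $A=B_{\rho_1}$.
\begin{enumerate}
\item We have $d_1=1$, and $A=\C[g_2,g_3]$ is a kernel. The polynomials $g_2,g_3$ are Danielewski, of types $d_2,d_3$. For suitable $f\in g_2+\C$ and $g\in g_3+\C$,
\[I_n=\big(f^{\,n-\lfloor n/d_3\rfloor}g^{\,n-\lfloor n/d_2\rfloor}\big).\]
\item Suppose that $d_2\ge2$, and put $s=b_\kappa$. Then $\beta_2<1$, and we may assume that $Ds=fg$. Let $e,k,\alpha,\alpha'$ be the integers of wall $2$. The minimal polynomial $Q(f,s)$ of $s$ modulo $g$ has leading form $(s^\alpha-cf^k)^e$ for the weights $(\alpha,k)$.
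\item Up to the order of the indices, the pairs $(d_2,\beta_2)$ and $(d_3,\beta_3)$ depend only on $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $w=(1,\varepsilon,0)\in C$ with $\varepsilon$ small and irrational, and put $K=\C(g_3)$. The graded pieces of $\gr_wB$ are free $\C[g_3]$-modules of rank one, indexed by the $(m_1,m_2)\in\N^2$ with $m_1\equiv m_2\pmod{d_3}$. Hence $\gr_wB\otimes K=K[u,v,s]/(uv-s^{d_3})$, where $u,s,v$ have degrees $d_3\varepsilon$, $1+\varepsilon$, $d_3$. Lift these generators, with $u\in A$. The lower terms of the lifted relation are multiples of $v$ by elements of $K$, and polynomials in $u,s$. Translating $u$ and then modifying $v$, we obtain $uv=p(s)$ with $\deg p=d_3$. So $g_3$ is Danielewski of type $d_3$, and $A=B\cap K[u]$ is a kernel. The same argument applies to $g_2$.

Write $A=\C[f_0,g_3]$. Then $f_0$ has degree one in $u$. For an order refining $w$, its leading exponent $m$ thus has $m_2=d_3$, and $m,\gamma_3$ generate $\Gamma\cap\{m_1=0\}$. Therefore $m=\gamma_2$, which gives $d_1=1$ and $A=\C[g_2,g_3]$.

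A special curve that is not a fibre of $g_3$ has type $d_3\ge2$. Since $d_3\ne d_2$, it is a fibre of $g_2$. The same holds with the indices exchanged, and the formula follows from Proposition~\ref{TwoPolynomials}.

(2) Applying (1) to the index $2$ shows that $\beta_2<1$. The semidegree $\rho_1$ is the degree with respect to $D$. So the $A$-module $F_1/F_0$ is generated by $b_\kappa$ if $d_3\ge2$, and by $b_{(1,0,1)}$ if $d_3=1$. In the second case the constant in $f$ is at our disposal. In both cases we get $Ds=fg$ after scaling $D$.

The polynomial $Q$ is monic of degree $d_2$ in $s$, and $g$ divides $Q(f,s)$. At a general point of wall $2$, the leading form of $Q$ is thus divisible by $g_3$ in the graded ring. By Lemma~\ref{Wall}(1), applied to wall $2$, it is divisible by $(s^\alpha-cf^k)^e$. So it is equal to this polynomial.

(3) The $d_i\ge2$ are the types of the special curves. By (2), $k/\alpha$ is the largest degree in $f$ of a difference of two Puiseux roots of $Q$ at infinity. For another chamber with the cusp $A$, the element $f'$ is an affine function of $f$ modulo $g$, and $s'\in\C^*(f'/f)s+A[f^{-1}]$. This does not change that degree, nor $\beta_2=\alpha/(kd_3)$.
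\end{proof}

Passing to a minimal chamber, we see that every side is generated by a Danielewski polynomial.

\subsection{Minimal chambers with a common side}

Step (B) of the next proof controls denominators by reducing a kernel element modulo a fibre. This technique comes from the study of families of plane coordinates, see \cite{Sathaye,Furter} and \cite[\S5.1]{BBP}.

\begin{proposition}\label{Transitive}
Let $C,C'$ be chambers that are minimal for a common side $\C[g]$, and let $A,A'$ be cusps of $C,C'$ containing $g$. Then $\psi(A)=A'$ for some $\psi\in G_g$.
\end{proposition}

\begin{proof}
We use the notation of Lemma~\ref{Cusp}, with $d=d_3$ and $K=\C(g)$. If $d_2=1$, choose $s$ with $Ds=f$. If $d_2\ge2$, take $s$ as in Lemma~\ref{Cusp}(2). Let $P(g,s)$ be the minimal polynomial of $s$ modulo $f$, which is monic of degree $d$. Put $v=P/f$ and
\[\DD=\C[g,f,v,s]\subset B.\]
This is a normal ring with the single relation $fv=P(g,s)$.

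The ideals $I_n$ show that $\DD=B$ if $d_2=1$. If $d_2\ge2$, they show that $B[g^{-1}]=\DD[g^{-1}]$ and $B[f^{-1}]=\DD[f^{-1},Q/g]$. In this case $X\to\Spec\DD$ contracts $\{g=0\}$ to a curve $\Lambda$, and $B$ consists of the elements of $\DD[g^{-1}]$ that have nonnegative order along $\Lambda$. We use primes for the objects attached to $C'$.

{\bf (A)} Suppose that $d_2\ge2$. By minimality $2\le\alpha<\alpha'$. Choose a place of $\Lambda$ at which $f$ has a pole. By Lemma~\ref{Cusp}(2), after a scaling the pole orders of $f,s,v$ are $\alpha,k,\alpha'$. We claim that every nonconstant element $y$ of a kernel of $\DD/g\DD$ has pole order at least $\alpha$, with equality only if $y\in\C f+\C$.

For these weights, the graded ring of $\DD/g\DD$ is
\[\C[f,v,s]/(fv-s^d)=\C[\eta_1,\eta_2]^{\mu_d}.\]
The leading part of the derivation lifts to a homogeneous locally nilpotent derivation of $\C[\eta_1,\eta_2]$. By Rentschler's theorem, its kernel is generated by a homogeneous variable. This variable is $\eta_1$ or $\eta_2$, because $\alpha,\alpha'\ge2$ are coprime. So the leading form of $y$ is a scalar multiple of a power of $f$ or of $v$, which gives the inequality.

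In case of equality, $y=cf+r(s)$. If $r$ were nonconstant, $f$ would be a nonconstant unit on a general level curve of $y$. This is impossible, as that curve is a union of lines.

{\bf (B)} Still assuming $d_2\ge2$, we show that every kernel containing $g$ lies in $\DD$. Multiplied by a suitable power of $g$, the corresponding derivation preserves $\DD$ and is nonzero modulo $g\DD$. If an element $b$ of the kernel is not in $\DD$, then $g^jb\in\DD\setminus g\DD$ for some $j\ge1$. The class of $g^jb$ is a nonzero element of a kernel of $\DD/g\DD$, and it vanishes on $\Lambda$. This contradicts (A).

In particular $f',v'\in\DD$, and $s'\in\DD$ by normality. So $\DD'\subset\DD\ne B$, whence $d_2'\ge2$. By symmetry $\DD=\DD'$, and then $\Lambda=\Lambda'$. Applying (A) to both chambers gives $f'\in\C f+\C+g\DD$. If $d_2=d_2'=1$, we have $\DD=\DD'=B$. Thus $\DD=\DD'$ in all cases.

{\bf (C)} We find a $\C[g]$-automorphism $\psi$ of $\DD$ with $\psi(f)=f'$. For $d=1$ this is clear, as $\DD=\C[g,f,v]=\C[g,f',v']$.

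Let $d\ge2$. By Theorem~\ref{Known}(3), some $K$-automorphism $\psi$ of $\DD\otimes K$ sends $K[f]$ to $K[f']$, and hence $f$ into $K^*f'$. Composing it with a scaling $(f,v)\mapsto(cf,c^{-1}v)$ and a triangular automorphism, we get
\[\psi(f)=f',\qquad\psi(s)=as'+b,\qquad a,b\in K.\]
The exchange $f\leftrightarrow v$ changes the sign of the relative form $\eta=df\wedge ds/f$, and the other maps used preserve it. So $a\eta'=\psi(\eta)=\pm\eta$. Both $\eta$ and $\eta'$ generate the relative dualising module of $\DD$, so $a\in\C^*$. The identity $P(g,as'+b)=a^dP'(g,s')$ then gives $b\in\C[g]$ and $\psi(v)=a^dv'$. So $\psi(\DD)=\DD$. This finishes the proof if $d_2=1$.

{\bf (D)} Let $d_2\ge2$. By (B), the reduction $\bar\psi$ of $\psi$ modulo $g$ preserves $\C[f]$. We show that it can be assumed to lift to a $\C[g]$-automorphism $\theta$ of $\DD$ preserving $A$. This is clear for $d=1$.

For $d\ge2$, we first arrange that $\psi(\eta)=\eta$. If $d=2$, compose if necessary with the involution of $\DD$ that fixes $f,v$ and exchanges the two roots of $P$.

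If $d\ge3$, suppose that $\psi(\eta)=-\eta$. Extend the local ring $\C[g]_{(g)}$ to a discrete valuation ring containing a root $s_1$ of $P$, and let $\ell$ be the divisor $\{f=0,\,s=s_1\}$. On the generic fibre, the exchange sends the class of $\ell$ to its opposite, and the other maps fix it. So $\ell+\psi(\ell)$ is principal on the generic fibre. It is then principal on the total space, because the special fibre is integral. On the special fibre it restricts to a principal divisor that is a sum of two lines in $\{f=0\}$. But a principal divisor supported on $\{f=0\}$ is a multiple of $\operatorname{div}f$, which is a sum of $d$ lines. This is a contradiction.

So $\bar\psi$ preserves $\C[f]$ and $\eta$. It therefore has the form $(f,s)\mapsto(cf,s+f\,r(f))$, and the same formula defines $\theta$.

Now $\psi\theta^{-1}$ is the identity modulo $g$. So it preserves $\Lambda$, hence $B$, and it sends $A$ to $A'$.
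\end{proof}

\section{Descent to a coordinate system}\label{Sec:Descent}

\subsection{The label of a chamber}

\begin{definition}
The \emph{label} $\Omega(C)\subset G/G'$ of a chamber $C$ is the set of cosets $\varphi G'$ such that some finite sequence of reductions leads from $C$ to $\varphi(C_0)$.
\end{definition}

The label may a priori be empty. We have $\Omega(\varphi(C_0))=\{\varphi G'\}$ and $\Omega(\psi(C))=\psi\,\Omega(C)$ for $\psi\in G$.

\begin{lemma}\label{Roots}
Let $w$ be an interior point of a chamber that has $\beta_i>\frac12$ for some $i$. Among these indices, choose $i$ with $w_i$ maximal. Let $r\in M$ be a \emph{root}, that is, an element with one coordinate equal to $-1$ and the others nonnegative. If $w\cdot r<0$, then $r_i\le0$.
\end{lemma}

\begin{proof}
Normalise $|w|=1$. Suppose that $r_j=-1$, $r_i=a>0$, $r_l=b\ge0$ and $w_j>aw_i+bw_l$. Then $w_j>w_i$, so $w_j<\beta_j<\frac12$ by the choice of $i$. This forces $b=0$. By \eqref{Congruence}, $d_j$ divides $a$ and $d_l$ divides $a+1$.

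In particular $a\ge2$, so $w_i<\frac14<w_l$, and therefore $\beta_l<\frac12$. Hence $w_i>\frac12-w_j$, which gives
\[\frac{a}{2a+2}<w_j<\beta_j<\frac12.\]
By Lemma~\ref{Wall}, $a/\beta_j=(a/\alpha)kd_id_l$ is an integer divisible by $d_l$. It must equal $2a+1$. So $d_l=1$, which contradicts $\beta_l<1$.
\end{proof}

\begin{proposition}\label{Label}
Let $C,C'$ be chambers.
\begin{enumerate}
\item The set $\Omega(C)$ has at most one element, and every reduction of $C$ has the same label as $C$.
\item If $\Omega(C)=\{\varphi G'\}$ and $\C[g]$ is a side of $C$, then $g\in\varphi(\LL)$.
\item If $C,C'$ have a common cusp, then $\Omega(C)=\Omega(C')$.
\item If $C,C'$ have a common side, then $\Omega(C)=\Omega(C')$.
\item If $C,C'$ have a common point of rank three, then $\Omega(C)=\Omega(C')$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove the five statements together, in this order, by induction on the largest index of the chambers involved.

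(1) This is clear for index $1$. Otherwise $\Omega(C)$ is the union of the labels of the reductions, so it suffices to compare two of them. If they are taken across the same wall, they have a common point of rank three by \eqref{Select}. If they are taken across walls $1$ and $2$, then $\beta_1+\beta_2>1$ and they have the common side $\C[g_3]$. In both cases the induction hypothesis applies.

(2) This is clear for index $1$, as $G'$ preserves $\LL$. Suppose that $N(C)>1$ and $g=g_3$. If $C$ is not minimal for this side, we use (1) and the induction hypothesis. Otherwise we may assume that $\beta_1=1$, and wall $3$ is descending because the label is nonempty. Then $\C[g_2]$ is a side of a reduction, so $g_2\in\varphi(\LL)$. By Lemma~\ref{Cusp}, $g_3$ is adjacent to $g_2$.

(3) By Lemma~\ref{Cusp}(3), the two chambers have the same numbers $d_i$ and $\beta_i$. For index $1$, note that an automorphism preserving $\C[y,z]$ is a product of an element of $G_x$ and an element of $G_y$. For larger index, if there is no descending wall then both labels are empty. Otherwise we may assume that $\beta_1=1$ and that wall $2$ is descending. The equation $g$ of the special curve of type $d_2$ generates a side of both chambers, and of their reductions across wall $2$. We conclude by (1) and the induction hypothesis.

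(4) By (1), we may assume that both chambers are minimal for the common side $\C[g]$. Proposition~\ref{Transitive} and (3) give $\Omega(C')=\psi\,\Omega(C)$ for some $\psi\in G_g$. If $\Omega(C)=\{\varphi G'\}$, then $\varphi^{-1}\psi\varphi\in G'$ by (2). So the labels are equal.

(5) We may assume that $\Omega(C)\ne\varnothing$, so that $C$ has some $\beta_i>\frac12$. The common point $w$ is interior to both chambers. Its value semigroup identifies their semigroups $\Gamma$. Choose $i$ as in Lemma~\ref{Roots} and put $w_t=w+t\rho_i$. These vectors have rank at least two. We claim that, as long as $w_t\in C$, it also lies in $C'$ and defines the same semidegree there.

This condition is closed, and it holds for small $t$ by Lemma~\ref{Germ}. Suppose that it holds up to some $t>0$ for which $w_t$ is interior to $C$. Then $w_t$ is interior to $C'$ by Lemma~\ref{Wall}(2). The two frames define two three-dimensional tori $T,T'$ of graded automorphisms of $\gr_{w_t}B$. Both preserve the filtration given by the direction $-\rho_i$, which is the same for the two frames.

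The Lie algebra of the stabiliser of this filtration is spanned by that of $T$ and by the derivations attached to the roots $r$ with $w_t\cdot r=0$ and $r_i\ge0$. Such a root has $w\cdot r=-tr_i\ne0$, so $w\cdot r<0$ and $r_i>0$. By Lemma~\ref{Roots} there is none. Hence $T=T'$, and the direction $\rho_i$ is also the same for the two frames. Lemma~\ref{Germ} extends the condition beyond $t$, which proves the claim.

If $\beta_i=1$, letting $t\to\infty$ gives a common cusp, and (3) applies. Otherwise we reach a point of rank two on the descending wall $i$ of $C$. By Lemma~\ref{Wall}(2), it lies on a wall of $C'$. As it satisfies only one rational linear relation, this is wall $i$, with the same $\beta_i$. The reductions across these walls both select the irreducible fibre of largest multiplicity. We conclude by \eqref{Select}, (1) and the induction hypothesis.
\end{proof}

\begin{corollary}\label{Chain}
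Let $A_0,\dots,A_n$ be subalgebras of $B$, each of which is a kernel or is factorially closed of transcendence degree one. Suppose that $A_{j-1}\cap A_j\ne\C$ for all $j$. If $A_0$ and $A_n$ are sides or cusps of chambers $C$ and $C'$, then $\Omega(C)=\Omega(C')$.
\end{corollary}

\begin{proof}
A cusp contains a side. Inserting intersections and deleting repetitions, we join a side of $C$ to a side of $C'$ by a chain
\[\C[f_0]\subset A'_1\supset\C[f_1]\subset\dots\subset A'_m\supset\C[f_m]\]
of distinct factorially closed algebras, where the $A'_j$ are kernels. All $f_j$ are Danielewski polynomials, by Theorem~\ref{Known}(2) and Lemma~\ref{Cusp}. By Proposition~\ref{TwoPolynomials}, $A'_j$ is the cusp of a chamber with side $\C[f_{j-1}]$, and of a chamber with side $\C[f_j]$. Now apply Proposition~\ref{Label}(3) and (4).
\end{proof}

\subsection{Chambers with a common positive point}

\begin{proposition}\label{Positive}
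Two chambers $C,C'$ with a common positive point $w$ have the same label.
\end{proposition}

\begin{proof}
By Proposition~\ref{Label}, we may assume that $w$ has rank at most two and, after reductions, that it lies on no descending wall of $C$ or $C'$. Put $Y=\Spec\gr_wB$.

{\bf (A)} Suppose that $w$ is interior to both chambers. The frames define maximal tori $T,T'$ of the group of graded automorphisms of $\gr_wB$. The identity component of this group is generated by $T$ and the root subgroups with $w\cdot r=0$. The roots with $|r|=0$ give a Levi subgroup, and those with $|r|>0$ give the unipotent radical; see \cite{Cox}. So the filtration given by a general direction $\delta$ close to $-\kappa$ is preserved by a Borel subgroup containing $T$. Choose $\delta'$ for $C'$ in the same way.

The two Borel subgroups contain a common maximal torus $T''$, which is conjugate to $T$ in the first and to $T'$ in the second. Its eigenvectors form a frame of $\gr_wB$ without shifts. Lemma~\ref{Extend} gives a chamber $C''$ with $w$ in its interior, and both $\delta$ and $\delta'$ are induced by directions of $C''$. By Lemma~\ref{Germ}, $C''$ has a point of rank three in common with $C$, and another with $C'$.

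From now on we may assume that $w$ lies on wall $3$ of $C$, so that $2\le\alpha<\alpha'$.

{\bf (B)} Suppose that $w$ has rank two. The quotient map $\lambda$ has three fibres that are reducible or multiple. On a toric variety there would be at most two. So $w$ lies on a wall of $C'$ as well. Neither wall is descending, so both chambers select the irreducible fibre of largest multiplicity, and \eqref{Select} applies.

{\bf (C)} Suppose that $w$ has rank one. Let $O\subset Y^*$ be a $\C^*$-orbit, with transversal singularity $A_{d-1}$, $d\ge1$. Let $\ell>0$ generate the group spanned by the degrees of the homogeneous functions that do not vanish on $O$. We call $d\ell$ the \emph{order} of $O$. Let $Y_{\max}$ be the union of the orbits of maximal order. It depends only on the semidegree $w$. We compute it using $C$.

Normalise $|w|=1$. Number the indices so that $w$ is not on wall $1$, and so that $w_1\ge w_2$ if $w$ is not on wall $2$. Then $w_2,w_3<\frac12$.

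The vector $-(0,1,1)$ points into the interior of $C$, since the walls through $w$ have $\beta_j<\frac12$. So $\sum a_mb_m\mapsto\min\{m_2+m_3\mid a_m\ne0\}$ is a valuation on $Y$ with graded ring $\C[\Gamma]$. Its centre is the closure $\Spec\C[g_1]$ of an orbit $O_1$. Elements of large valuation lie in the ideal $(g_2,g_3)$, as this holds in $\C[\Gamma]$. Hence $O_1=\{g_2=g_3=0\}\cap Y^*$.

The equation $uv=s^{d_1}$ has no nontrivial deformation by terms of higher weight. So the transversal singularity along $O_1$ is $\A^2/\mu_{d_1}$, and our valuation is the one induced by the multiplicity on $\A^2$. We call it the \emph{natural valuation} of the orbit. The order of $O_1$ is $d_1h_1w_1=Nw_1$.

We claim that all orbits with $g_3\ne0$ have smaller order. We use the equation of Lemma~\ref{Wall}(1), where $s$ has degree $1$ and $g_3$ has degree $\alpha/k$. If $s\ne0$ on the orbit, its order is at most
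\[\frac ek=\frac{N}{\alpha(\alpha+\alpha')}\le N\Big(\frac12-w_3\Big)<Nw_1.\]
If $s=0$, then $Y$ is smooth along the orbit, and $g_2\ne0$ on it. So its order is at most $Nw_j/d_j$ for $j=2,3$. Suppose that $w_1\le w_j/d_j$ for both $j$.
\begin{itemize}
\item If $w$ is not on wall $2$, then $w_1>\frac14>w_3/d_3$, a contradiction.
\item If $w$ is on wall $2$, then $w_j/d_j\le1-2w_j$ for $j=2,3$ by Lemma~\ref{Wall}. The two right-hand sides add up to $2w_1$, so equality holds throughout. This gives $w_2=w_3$ and $d_2=d_3\ge2$, contradicting Lemma~\ref{Shape}(2).
\end{itemize}
This proves the claim.

If $w$ is on wall $2$, the claim also applies to $g_2$, and $Y_{\max}=O_1$. Otherwise, by Lemma~\ref{Wall}(2), the divisor $\{g_3=0\}$ consists of $O_1$, of the analogous orbit $O_2$, and of orbits that all have the same order. This order divides those of $O_1$ and $O_2$. So $Y_{\max}$ is $O_1$, or $O_1\cup O_2$, or this divisor. The natural valuation of the divisor is by definition its order of vanishing, and it is given by the direction $-\rho_3$ of $C$.

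Thus the natural valuation of each component of $Y_{\max}$ is given by a direction of $C$. The same holds for $C'$ if $w$ lies on one of its walls. It also holds if $w$ is interior to $C'$, because $Y_{\max}$ is then invariant under the torus, so that its components are axes or a coordinate divisor. By Lemma~\ref{Germ}, $C$ and $C'$ have a common positive point of rank two. This case was settled in (A) and (B).
\end{proof}

\section{Joining two coordinate systems}\label{Sec:Path}

\subsection{A path of divisors}

Fix $\varphi\in G$. The coordinate systems $(x,y,z)$ and $(\varphi(x),\varphi(y),\varphi(z))$ give two embeddings $X\subset\PP^3$. Choose a smooth projective $Z\supset X$ dominating both, with simple normal crossing boundary $\Delta=\sum E_i$. The $E_i$ form a basis of $\operatorname{Pic}Z$. We take $K_Z=\operatorname{div}\omega$ and write $K_Z+\Delta=-\sum a_iE_i$. All divisors below are supported on $\Delta$, so that their sections are elements of $B$.

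Let $P_0,P_1$ be the pull-backs of the two planes at infinity. Let $H$ be a small and general ample $\Q$-divisor with positive coefficients. For $t\in[0,1]$, put
\[H_t=(1-t)P_0+tP_1+H,\qquad L_t=K_Z+\Delta+c_tH_t,\]
where $c_t>0$ is minimal such that $L_t$ is pseudo-effective. By \cite[Theorem~D and Corollary~1.1.5]{BCHM}, the $L_t$ form a path of finitely many segments, whose vertices are $\Q$-divisors with a nonzero section of some multiple.

The coefficients of $K_Z+\Delta+3P_0$ are the log discrepancies of $\PP^3$ with its plane at infinity. They are all positive, except for the coefficient of the plane, which is zero. For $t$ and $H$ small, take $c$ close to $3$ so that this coefficient vanishes in $K_Z+\Delta+cH_t$. The resulting divisor is effective and exceptional over $\PP^3$, so it is $L_t$. Hence there is $t_0>0$, independent of the small divisor $H$, such that for $t\le t_0$ the only vanishing coefficient of the effective divisor $L_t$ is that of the first plane. The same holds with the second plane for $t\ge1-t_0$.

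A \emph{monomial semidegree} is the negative $w$ of a nontrivial monomial valuation at the generic point of a stratum of $\Delta$. If its weights are $\tau_i\ge0$, we put $w(\sum l_iE_i)=\sum\tau_il_i$. Every section $b$ of a divisor $L$ satisfies $w(b)\le w(L)$.

\begin{lemma}\label{Facet}
For every rational $t$, there is a nonnegative monomial semidegree $w$ with $w(L_t)=0$, such that $B_w$ is a kernel or has transcendence degree at most one.
\end{lemma}

\begin{proof}
Run a $(K_Z+\Delta)$-minimal model program with scaling of $H_t$. It ends with a dlt Mori fibre space $(Z',\Delta')$, on whose general fibre $F$ the image of $L_t$ is numerically trivial. Let $E_1,\dots,E_r$ be the restrictions to $F$ of the components that meet $F$. There is at least one, as $K_{Z'}+\Delta'$ is supported on $\Delta'$. They are ample, and there are $m_i>0$ such that the $m_iE_i$ are linearly equivalent Cartier divisors.

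The intersections $E_1\cap\dots\cap E_j$ are dlt log Fano pairs by adjunction. They are connected by ampleness, hence irreducible, as long as their dimension is positive. A log Fano curve meets the remaining boundary in at most one point. So $W=E_1\cap\dots\cap E_r$ is irreducible of codimension $r$ in $F$.

Let $w$ be the monomial semidegree with weights $1/m_i$ at the corresponding stratum of $\Delta'$. The map $Z'\dashrightarrow Z$ is an isomorphism at the generic point of this stratum. So $w$ is monomial on $Z$, and $w(L_t)=0$.

The divisors $m_iE_i$ define a morphism $\tilde F\to\PP^{r-1}$ from the normalised blow-up of their common scheme of zeros. This scheme is a complete intersection, so its preimage is a single divisor, the one given by $w$. A general fibre is complete of positive dimension. It meets the boundary, and does so only along that divisor. An element $b\in B$ with $w(b)<0$ is regular on this fibre and has a zero on each component. Hence $b=0$, and $w$ is nonnegative.

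Suppose that $B_w$ has transcendence degree two. The generic fibre of the corresponding map is a smooth, geometrically integral affine curve, and $w$ is one of its places at infinity. It is the only one, since no nonzero regular function vanishes there. The form $\omega$ induces a $1$-form on this curve without zeros or poles. At infinity it has a pole of order at least two, because $w(-K_Z-\Delta)=c_t\,w(H_t)>0$. So the curve is the affine line, and $B_w$ is a kernel.
\end{proof}

\subsection{The degeneration at a vertex}

\begin{proposition}\label{Edge}
Let $L=L_t$ be a vertex of the path such that all sections of its multiples are constant. Let $w^-,w^+$ be nonproportional nonnegative monomial semidegrees with $w^\pm(L)=0$. Then some chamber contains $w^-$ and $w^+$.
\end{proposition}

\begin{proof}
{\bf (A)} The divisor $L$ is effective, and at least two of its coefficients vanish. If the coefficient of $E_i$ vanishes, then $a_i>0$ and $\ord_{E_i}(H_t)/a_i=1/c_t$. The left-hand sides are affine functions of $t$ with general constant terms. No two of them coincide, and no three agree at a point. So exactly two coefficients vanish, say those of $E_1$ and $E_2$.

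Put $a=(a_1,a_2)$ and $p_j=(\ord_{E_1}P_j,\ord_{E_2}P_j)$ for $j=0,1$. Let $\varepsilon_j=p_{j1}/a_1-p_{j2}/a_2$, and define $\varepsilon_H\ne0$ in the same way. Then $(1-t)\varepsilon_0+t\varepsilon_1+\varepsilon_H=0$. There are finitely many possible values of $\varepsilon_0,\varepsilon_1$, and $t_0\le t\le1-t_0$. As $H$ is small, this forces $\varepsilon_0\varepsilon_1<0$. Thus $p_0,p_1$ are linearly independent, and $a$ lies in the cone that they span.

{\bf (B)} A minimal model $Z\dashrightarrow Z'$ of $L$ contracts exactly the components of $L$, and is an isomorphism outside them. The variety $Z'$ is of Fano type, and its class group has the basis $E_1,E_2$. Its Cox ring
\[\mathcal R=\bigoplus_{n_1,n_2}H^0(Z',n_1E_1+n_2E_2)\,t_1^{n_1}t_2^{n_2}\subset B[t_1^{\pm1},t_2^{\pm1}]\]
is factorial, and it is finitely generated by \cite[Corollary~1.3.2]{BCHM}. We claim that $(\Spec\mathcal R,\{t_1t_2=0\})$ is dlt.

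Its log canonical module is generated by $t_1^{a_1}t_2^{a_2}\,\omega\wedge\frac{dt_1}{t_1}\wedge\frac{dt_2}{t_2}$. It suffices to consider divisorial valuations $v$ centred on $\Spec\mathcal R$ that are invariant under $(\C^*)^2$. Let $v_0$ be the restriction of $v$ to $\C(X)$, and put $\tau_i=v(t_i)$. The linear form
\[\theta(P)=\tau_1\ord_{E_1}P+\tau_2\ord_{E_2}P-v_0(P)\]
is nonnegative on ample divisors $P$, as one sees by evaluating $v$ on a general section of a multiple of $P$. The log discrepancy of $v$ equals
\[A_{Z,\Delta}(v_0)+v_0(L)+c_t\,\theta(H_t),\]
where $A_{Z,\Delta}$ is the log discrepancy on $(Z,\Delta)$.

The three terms are nonnegative. If the first two vanish, then $v_0$ is trivial or monomial in $E_1,E_2$. If the third also vanishes, then $\theta=0$, because $H_t$ is ample. So the weights of $v_0$ are $\tau_1,\tau_2$. The centre of $v$ is then the preimage of a stratum of $E_1+E_2$ in the $(\C^*)^2$-torsor over $Z\setminus\operatorname{Supp}L$, where the pair has simple normal crossings. This proves the claim.

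Let $Y=\Spec\mathcal R/(t_1,t_2)$. The effective cone of $Z'$ is strictly convex, so $Y$ is a nonempty connected cone. Its components are minimal log canonical centres. By \cite[Theorem~4.16]{Kollar} and adjunction, $Y$ is therefore an integral Gorenstein klt threefold. The torus $T=(\C^*)^2$ acts faithfully on it, and its volume form has degree $a$.

The ring $\mathcal R$ is free over $\C[t_1,t_2]$, so a homogeneous basis of $\C[Y]$ lifts to a basis of $B$. In this basis the products of $B$ and $\C[Y]$ differ by terms of smaller bidegree. The monomial semidegrees in $E_1,E_2$, among them $w^\pm$, are given by linear forms in the bidegree. By Lemma~\ref{Extend}, it remains to find a frame of $\C[Y]$ consisting of homogeneous elements.

{\bf (C)} By Lemma~\ref{Topology}, $\Cl(Y)$ is finite. Consider the rational quotient $Y\dashrightarrow\PP^1$ by $T$. Let $n_q$ be the number of prime divisors in the fibre over $q$, and let $n_{\mathrm h}$ be the number of invariant prime divisors dominating $\PP^1$. Counting invariant divisors and homogeneous rational functions, we find that the finiteness of $\Cl(Y)$ means
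\begin{equation}\label{Count}
n_{\mathrm h}+\sum_q(n_q-1)=1.
\end{equation}

For $j=0,1$, a general affine function of the $j$-th coordinate system has a leading form $y_j\in\C[Y]$ of degree $p_j$. This function lies in a kernel of $B$. Taking leading parts, we get a nonzero homogeneous locally nilpotent derivation $\partial_j$ of $\C[Y]$ with $\partial_jy_j=0$.

Suppose that $\partial_j$ annihilates $\C(\PP^1)$. Then the zero set of a homogeneous local slice contains a divisor that dominates $\PP^1$ and on which $y_j\ne0$. By \eqref{Count} there is only one divisor dominating $\PP^1$, and the degrees of the functions that do not vanish on it lie on a line. As $p_0,p_1$ are independent, this cannot happen for both $j$.

So at least one $\partial_j$ acts nontrivially on $\C(\PP^1)$. For any such $j$, the group $T\ltimes\mathbb G_a$ has an open orbit, on which $y_j$ has no zero. The stabiliser is finite, hence conjugate to a subgroup of $T$. So the quotient of this orbit by $T$ is $\A^1/\mu_n$ for some $n$. The orbit therefore misses one fibre and meets every other fibre in one component, which is reduced with at most one exception. In particular, at most two fibres have no reduced component.

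We now use the description of Cox rings in complexity one \cite{HS,HW}. The Cox ring of $Y$ is generated by the equations of the invariant prime divisors, and its relations are the linear relations between the equations of the fibres.

If at most two fibres are reducible or multiple, this ring is a polynomial ring. Then $Y$ is a Gorenstein simplicial toric variety, and its monomials form a frame.

Otherwise, by \eqref{Count} and the above, we have $n_{\mathrm h}=0$, there are two irreducible multiple fibres, and one further fibre has two components, one of which is reduced. So $Y$ is the quotient of a hypersurface
\[u^nv=\sigma^\alpha-\xi^{\alpha'},\qquad\alpha,\alpha'\ge2,\]
by a finite diagonal group acting freely in codimension one. As $n_{\mathrm h}=0$, both $\partial_0$ and $\partial_1$ act nontrivially on $\C(\PP^1)$.

Suppose that $n\ge2$. Each of the two open orbits meets one of the irreducible multiple fibres, misses the other, and so meets $\{v=0\}$. Thus $y_j$ is a monomial in $u$ and one of $\sigma,\xi$. So $p_0,p_1$, and with them $a$, lie in the cone spanned by the independent vectors $\deg u$ and $\deg\sigma$. But the volume form is $du\wedge d\sigma\wedge d\xi/u^n$, so that
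\[a=(1+\alpha/\alpha')\deg\sigma-(n-1)\deg u.\]
This is a contradiction, and $n=1$.

The invariant monomials in $\sigma$, $\xi$ and one of $u,v$ then form a frame. Its toric variety is the quotient of $\{uv=\sigma^\alpha\}\subset\A^4$ by the same group, which preserves the volume form.
\end{proof}

\subsection{Generators}

\begin{proof}[Proof of Theorem~\ref{ThmA}]
Let $\varphi\in G$ and consider the path $(L_t)$. Applying Lemma~\ref{Facet} at an interior rational point of each segment, we obtain semidegrees $w^1,\dots,w^n$. Each $w^j$ is nonnegative on the divisors that have a section, so it vanishes on its whole segment. By the description of the two ends of the path, $w^1$ and $w^n$ are multiples of the total degrees in the two coordinate systems. So they are positive points of $C_0$ and $\varphi(C_0)$.

Consider the vertex $L$ between $w^j$ and $w^{j+1}$. If a multiple of $L$ has a nonconstant section, then this section lies in $B_{w^j}\cap B_{w^{j+1}}$. Otherwise, the two semidegrees are proportional, or they lie in a common chamber by Proposition~\ref{Edge}.

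We thus get a sequence of chambers from $C_0$ to $\varphi(C_0)$. Two consecutive ones either have a common positive point, or have sides or cusps that are joined as in Corollary~\ref{Chain}. By Proposition~\ref{Positive} and Corollary~\ref{Chain}, they all have the same label. Hence $G'=\varphi G'$, that is, $\varphi\in G'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmB}]
Call two triples of generators of $\C(x,y,z)$ equivalent if they are related by a composition of the maps in the statement. To a kernel $A$, attach the triples $(f,g,s)$ such that $\C(f,g)$ is the fraction field of $A$ and $s\in F_1\setminus A$. By the Noether--Castelnuovo theorem, they are all equivalent.

Let two kernels contain the same Danielewski polynomial $g$. By Theorem~\ref{Known}(3), they are joined by a chain of kernels in which consecutive terms are $B\cap K[u]$ and $B\cap K[v]$ for some presentation $uv=p(s)$. The triples $(g,u,s)$ and $(g,v,s)$ are equivalent, so the two kernels give the same class. Therefore every kernel that meets $\LL$ gives the class of $(x,y,z)$.

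By Theorem~\ref{ThmA}, every $\varphi\in G$ preserves $\LL$. So the kernel $\C[\varphi(x),\varphi(y)]$ meets $\LL$, and $(\varphi(x),\varphi(y),\varphi(z))$ is equivalent to $(x,y,z)$.
\end{proof}

\end{document}
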